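\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{theointro}{Theorem}
\newtheorem{corintro}[theointro]{Corollary}

\newcommand{\calc}{\mathcal{C}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\Gb}{\overline{\Gamma}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bone}{\beta_1^{(2)}}

\title{Measure equivalence rigidity of relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

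\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finitely presented relatively hyperbolic group with no nontrivial finite normal subgroup. Assume that its first $\ell^2$-Betti number vanishes, and that its Bowditch boundary is a Peano continuum without local cut points. The peripheral subgroups are one-ended, and are taken in a class which contains the infinite amenable groups and many nonamenable ones. We prove that the countable groups measure equivalent to $\Gamma$ are, up to finite kernel, the lattices in a single locally compact group. No integrability is required of the couplings. Applications include the recovery of the peripheral subgroups up to quasi-isometry, and a superrigidity theorem for negatively curved manifolds with cusps.
\end{abstract}

\section*{Introduction}

Gromov's notion of \emph{measure equivalence} imitates the relation between two lattices in one locally compact group. Two countable groups are measure equivalent if they have commuting, free, measure-preserving actions on a nonzero standard measure space, each with a fundamental domain of finite measure. Such a space is called a \emph{coupling}. The rigidity problem asks when the lattice construction accounts for the whole class of a given group.

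It is far from doing so for infinite amenable groups, which form a single class by the theorem of Ornstein and Weiss \cite{OW}. It does for lattices in simple Lie groups of higher rank, by work of Furman \cite{Fur}. Mapping class groups of most surfaces \cite{Kid} and $\mathrm{Out}(F_N)$ for $N\ge 3$ \cite{GH} are even \emph{ME-superrigid}: their classes contain only virtually isomorphic groups. These proofs, like those of Monod and Shalom for products \cite{MS}, rest on higher rank features, such as a connected pattern of commuting subgroups.

In a relatively hyperbolic group, such features are confined to the peripheral subgroups, and distinct peripheral subgroups have finite intersection. Much less is known there. Mineyev, Monod and Shalom \cite{MMS} showed that negative curvature leaves a trace in bounded cohomology which survives measure equivalence. Finer results have assumed control on the cocycles of the coupling. Bader, Furman and Sauer \cite{BFS1} proved the rigidity of lattices in $\mathrm{Isom}(\mathbb{H}^n)$, $n\ge 3$, for integrable couplings, and Delabie, Koivisto, Le Ma\^itre and Tessera \cite{DKLT} gave integrability conditions under which hyperbolicity is preserved. For arbitrary couplings one has to exclude some groups, since every free product of two infinite amenable groups is measure equivalent to $F_2$, see \cite{Gab}.

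We prove rigidity for arbitrary couplings under two conditions, one on the first $\ell^2$-Betti number $\bone$ and one on the boundary. The peripheral subgroups are taken in the following class. Let $\cale$ be the smallest class of countable groups which contains the infinite amenable groups, and contains every group of one of the forms
\begin{itemize}
\item $\langle Q,Q'\rangle$, where $Q,Q'\in\cale$ and $Q\cap Q'$ is infinite;
\item $\langle Q,g\rangle$, where $Q\in\cale$ and $Q\cap gQg^{-1}$ is infinite.
\end{itemize}
A finitely generated group lies in $\cale$ if it has an infinite amenable normal subgroup, or if it is a product of two infinite groups and is not torsion. It also lies in $\cale$ if it has a finite generating set of infinite order elements whose commutation graph is connected. This covers one-ended right-angled Artin groups, mapping class groups in genus at least $2$, and $\mathrm{SL}_n(\ZZ)$ for $n\ge 3$.

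\begin{theointro}\label{main}
Let $\Gamma$ be a finitely presented group with no nontrivial finite normal subgroup, which is non-elementary hyperbolic relative to a finite family $\calp$ of one-ended subgroups in $\cale$. Assume that $\bone(\Gamma)=0$, and that the Bowditch boundary is connected, locally connected, and has no local cut point.

Then $\Gamma$ is a lattice in a locally compact second countable group $G$ with the following property. A countable group is measure equivalent to $\Gamma$ if and only if it has a homomorphism to $G$ whose kernel is finite and whose image is a lattice.
\end{theointro}

The family $\calp$ may mix amenable and nonamenable groups, and may be empty. The condition on the boundary is the topological form of the absence of splittings over elementary subgroups. We recall this in Section~\ref{sec:examples}, where we also explain that every finitely presented, torsion-free, one-ended group in $\cale$ occurs as a peripheral subgroup in the theorem. We do not treat groups which split, or for which $\bone>0$.

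\paragraph*{Consequences.} A non-uniform lattice in a rank one Lie group is measure equivalent to a uniform one, so measure equivalence can erase cusps. In our setting, and among groups with bounded torsion, this is the only way in which it can do so. Here \emph{bounded torsion} means that there is a bound on the orders of finite subgroups.

\begin{corintro}\label{cor:qi}
Let $\Gamma$ be as in Theorem~\ref{main}. Assume that it has bounded torsion and is not virtually isomorphic to a lattice in a simple Lie group of rank one. Let $\Lambda$ be a countable group with bounded torsion which is measure equivalent to $\Gamma$.

Then $\Gamma$ and $\Lambda$ act properly and cocompactly on a common connected, locally finite graph. In particular $\Lambda$ is quasi-isometric to $\Gamma$, and it is hyperbolic relative to subgroups that are each quasi-isometric to a member of $\calp$.
\end{corintro}

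Thus the rank of a peripheral subgroup $\ZZ^n$, or $F_2\times\ZZ^n$, is remembered, although the measure equivalence class of that subgroup does not depend on $n\ge 1$.

When the boundary is a sphere, the group $G$ is discrete. This step, and no other, uses the solution of the Hilbert--Smith conjecture given in the preprint \cite{OAI}. For spheres of dimension at most $3$ the earlier results suffice, see \cite{Par}.

\begin{corintro}\label{cor:sphere}
Let $\Gamma$ be as in Corollary~\ref{cor:qi}. If its Bowditch boundary is a sphere, then $\Gamma$ is ME-superrigid.

In particular, let $N$ be a complete manifold of finite volume, pinched negative curvature and dimension at least $3$, with $\bone(\pi_1N)=0$. Then $\pi_1N$ is either ME-superrigid or virtually a lattice in a simple Lie group of rank one.
\end{corintro}

\paragraph*{Proof strategy.} By an argument of Furman \cite{Fur}, it is enough to understand the couplings of $\Gamma$ with itself. We think of such a coupling as a stationary random map from a source copy of $\Gamma$ to a target copy. The main task is to show that these maps, once recentered, form a tight family, with bounds that do not depend on the coupling.

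Fix a point of the target. The edges of the source whose images pass near that point define a $1$-cochain. By thinness of triangles its coboundary has finite support, of bounded average size. If the coupling is not integrable, the cochain itself may have infinite support. We compare two independent samples with the same coboundary. The vanishing of $\bone$ forces them to agree with high probability after a change of gauge, and their most likely values form a primitive with finite support. A linear coisoperimetric inequality, which comes from the topology of the boundary, then bounds the size of this primitive.

This controls the map outside the cusps, but says nothing on the length of its excursions into them. For a fixed cusp of the target, we consider the set of points of the source which see that cusp. Using arguments in the spirit of Adams \cite{Ada} and a version of a lemma of Benjamini and Schramm \cite{BS}, we show that this set is sparse away from two directions. Such a set does not separate the source, and walking around it bounds the excursions.

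Tightness makes the self-couplings, in a reduced form, into a compact convex semigroup. This semigroup has an absorbing element, which we identify with the Haar measure of $G$.

\section{Facts about relatively hyperbolic groups}\label{sec:geometry}

Throughout the paper, $\Gamma$ is finitely generated and non-elementary hyperbolic relative to a finite family $\calp$ of infinite, finitely generated, proper subgroups. Further assumptions are introduced where they are needed.

\subsection{The cusped space}

We refer to \cite{Bow,GM} for background. Fix a finite symmetric generating set $S$ which contains $1$ and a generating set of each $P\in\calp$. If $\Gamma$ is finitely presented, we take $S$ so large that the relations $st=u$ with $s,t,u\in S$ present $\Gamma$. A \emph{path in $\Gamma$} is a sequence $\gamma_0,\dots,\gamma_\ell$ with $\gamma_{i-1}^{-1}\gamma_i\in S$. We write $(w_n)$ and $(w'_n)$ for two independent random walks issued from $1$, with steps uniform in $S$.

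The \emph{cusped space} $(X,d)$ is obtained by gluing a combinatorial horoball to the Cayley graph along each peripheral coset. It is a locally finite hyperbolic graph, and its boundary $M$ is the Bowditch boundary. Let $\Pi\subseteq M$ be the set of parabolic points. The \emph{depth} of a vertex is its distance to $\Gamma$. For $\pi\in\Pi$, we write $\Gamma_\pi$ for the corresponding coset, and $H_\pi$ for the set of vertices of positive depth in its horoball. For $\xi\in M$ we put
\[b_\xi(x,y)=\limsup_{z\to\xi}\,(d(x,z)-d(y,z)).\]
Up to uniformly bounded errors, $b_\xi$ satisfies the cocycle identity and equals $d(x,y)-2(x|\xi)_y$.

The space $\Gb=\Gamma\sqcup M$ is compact. For a small $\kappa>0$, it has a compatible metric $\rho$ whose translates $\rho_\gamma(x,y)=\rho(\gamma^{-1}x,\gamma^{-1}y)$ satisfy
\begin{equation}\label{eq:visual}
\rho_\gamma(x,y)\asymp e^{-\kappa\, d(\gamma,[x,y])}\qquad (x\neq y).
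\end{equation}
We will use the following standard facts.
\begin{itemize}
\item For every $R$, the balls of radius $R$ in $X$ contain boundedly many elements of $\Gamma$.
\item Horoballs are uniformly quasiconvex, and $b_\pi$ is uniformly bounded on $\Gamma_\pi\times\Gamma_\pi$. The coset $\Gamma_\pi$ accumulates only at $\pi$, and only finitely many cosets have $\rho$-diameter above a given positive number.
\item A geodesic segment which stays in a horoball at bounded depth has bounded length. The depth tends to infinity along a ray to a parabolic point. A ray to any other point meets $\Gamma$ infinitely often.
\item No probability measure on $M$ is $\Gamma$-invariant. If $\nu\in\Prob(M)$ has no atom and $\gamma_n\to\xi\in M$, then $\gamma_n\nu\to\delta_\xi$.
\item The law of $w_n$ converges in $\Prob(\Gb)$ to a non-atomic measure $\nu_0$ on $M$, see \cite{MT}.
\end{itemize}

\begin{lemma}\label{lem:triples}
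For $x,y,z\in\Gb$, let $\rho^{\min}_\gamma$ and $\rho^{\max}_\gamma$ be the least and the greatest of their three mutual $\rho_\gamma$-distances. For every $r>0$, the sum of $\rho_\gamma^{\min}$ over all $\gamma$ with $\rho_\gamma^{\max}\ge r$ is bounded independently of $x,y,z$.
\end{lemma}

\begin{proof}
We may assume that the points are distinct. Let $c$ be a center of the triangle they span. If $\rho^{\max}_\gamma\ge r$, then $\gamma$ is at bounded distance from a side. So there are boundedly many such $\gamma$ at each given distance from $c$. Each of them is at distance at least $d(\gamma,c)-O(1)$ from some side, and \eqref{eq:visual} bounds the sum by a geometric series.
\end{proof}

\subsection{Sparse sets, after Benjamini and Schramm}

\begin{de}
A subset of $\Gamma$ is \emph{$(r,k)$-sparse} if there are two closed $\rho$-balls of radius $r$ in $\Gb$ outside which it has fewer than $k$ elements.
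\end{de}

The $(r,k)$-sparse sets form a compact subset of $\{0,1\}^\Gamma$, stable under taking subsets. In particular a set which is not $(r,k)$-sparse has a finite subset which is not.

The next lemma adapts \cite[Lemma~2.3]{BS}, a statement on finite subsets of the plane. We give it the form of a mass transport, so that it also applies to infinite sets.

\begin{lemma}\label{lem:magic}
For every $r>0$ there is $C_r$ with the following property. Let $k\ge 1$, let $o\in M$, and let $A\subseteq\Gamma$ have no accumulation point other than $o$. Say that $\gamma\in\Gamma$ is \emph{crowded} if $\gamma^{-1}A$ is not $(r,k)$-sparse. Then there is a function $T:\Gamma\times A\to[0,\infty)$ such that
\[\sum_{y\in A}T(\gamma,y)\ge 1\ \text{ for crowded }\gamma,\qquad \sum_{\gamma\in\Gamma}T(\gamma,y)\le \frac{C_r}{k}\ \text{ for }y\in A.\]
It can be chosen to depend on $(A,o)$ in a Borel and equivariant way. In particular, a finite set $A$ has at most $C_r|A|/k$ crowded elements.
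\end{lemma}

\begin{proof}
All constants below depend only on $r$. Write $B_\gamma$ for closed $\rho_\gamma$-balls, and put
\[\mathrm{Sh}(\gamma)=\{z\in\Gb:\rho_\gamma(o,z)\ge r/2\}.\]
Cover $\Gb$ by $N_0$ sets of diameter at most $r/8$. Let $\gamma$ be crowded. Applying the pigeonhole principle twice, we find $x_\gamma,x'_\gamma\in A$ such that $o,x_\gamma,x'_\gamma$ are at mutual $\rho_\gamma$-distances greater than $r$, and such that $B_\gamma(x_\gamma,r/8)$ and $B_\gamma(x'_\gamma,r/8)$ each contain at least $k/N_0$ points of $A$. We choose $\gamma^{-1}x_\gamma$ and $\gamma^{-1}x'_\gamma$ as Borel functions of $(\gamma^{-1}A,\gamma^{-1}o)$. For $t\in[r/8,r/4]$, the balls $B_\gamma(x_\gamma,t)$ and $B_\gamma(x'_\gamma,t)$ are disjoint and lie in $\mathrm{Sh}(\gamma)$. Their intersections with $A$ are finite. Let $D_\gamma^t$ be the smaller intersection, or the first one in case of a tie.

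Suppose that $\mathrm{Sh}(\gamma)$ and $\mathrm{Sh}(\gamma')$ share a point $z$. Then $\gamma$ and $\gamma'$ lie at bounded distance from $[z,o]$, say with $\gamma$ on the side of $o$. Every geodesic from $o$ to a point of $\mathrm{Sh}(\gamma')$ passes near $\gamma'$. So there is a constant $C$ such that $\gamma$ is within $C$ of a geodesic $[\gamma',o]$, and such that $\mathrm{Sh}(\gamma')$ has $\rho_\gamma$-diameter at most $Ce^{-\kappa d(\gamma,\gamma')}$. We write $\gamma\prec\gamma'$ when these two properties hold.

Fix $R>0$. Say that a crowded element $\gamma'$ is \emph{$t$-safe} if, for every crowded $\gamma\prec\gamma'$ with $d(\gamma,\gamma')\ge R$, each of the balls $B_\gamma(x_\gamma,t)$ and $B_\gamma(x'_\gamma,t)$ either contains $\mathrm{Sh}(\gamma')$ or misses it. The set of $t$ for which $\gamma'$ is not safe has length at most
\[\sum_{\gamma\prec\gamma',\ d(\gamma,\gamma')\ge R}2Ce^{-\kappa d(\gamma,\gamma')}=O(e^{-\kappa R}).\]
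We choose $R$ so that this is at most half the length of $[r/8,r/4]$. Put $T^t(\gamma,y)=2/|D^t_\gamma|$ if $\gamma$ is $t$-safe and $y\in D_\gamma^t$, and $T^t(\gamma,y)=0$ otherwise. Let $T$ be the average of $T^t$ over $t$. The first inequality holds.

For the second, fix $y$ and $t$. Consider two $t$-safe elements $\gamma,\gamma'$ at distance at least $R$, with $y\in D^t_\gamma\cap D^t_{\gamma'}$. We may assume $\gamma\prec\gamma'$. Then $\mathrm{Sh}(\gamma')$ lies in the ball defining $D_\gamma^t$, and hence $|D^t_\gamma|\ge 2|D^t_{\gamma'}|$. It follows that for each $j$, boundedly many $\gamma$ satisfy $T^t(\gamma,y)>0$ and $2^j\le|D_\gamma^t|<2^{j+1}$. As $|D_\gamma^t|\ge k/N_0$, the sum over $\gamma$ is $O(1/k)$.
\end{proof}

\subsection{Walking around a sparse set}

In the rest of Section~\ref{sec:geometry}, we assume that the groups in $\calp$ are one-ended, and that $M$ is connected, locally connected and without local cut points. Thus a connected open subset of $M$ remains connected after the removal of finitely many points.

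\begin{lemma}\label{lem:paths}
For every $\eta>0$ there is $\eta'>0$ such that any $x,y\in\Gamma$ with $\rho(x,y)<\eta'$ are joined by a path in $\Gamma$ of $\rho$-diameter less than $\eta$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $x_n,y_n$ converging to a common point $\xi\in M$. By \eqref{eq:visual}, the elements of $\Gamma$ on $[x_n,y_n]$ converge uniformly to $\xi$. Replace each excursion of this geodesic into a horoball $H_\pi$ by a path in $\Gamma_\pi$. For large $n$, either $\Gamma_\pi$ has diameter less than $\eta/4$, or $\pi=\xi$. In the second case the ends of the excursion go to infinity in $\Gamma_\xi$. By one-endedness we can choose the connecting paths so that they go to infinity too, and they then converge to $\xi$. The resulting path has diameter less than $\eta$ for large $n$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:avoid}
For every $\varepsilon>0$ there is $r>0$ such that, for every $k$, there are $n$ and $\ell$ with the following property. If $A$ is $(r,k)$-sparse, then with probability greater than $1-\varepsilon$, the points $w_n$ and $w'_{n+1}$ are joined by a path in $\Gamma\setminus A$ of length at most $\ell$.
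\end{lemma}

\begin{proof}
Call a connected open set $O\subseteq M$ \emph{large} if $\nu_0(O)^2>1-\varepsilon$. Every connected open set is exhausted by relatively compact connected open subsets. So if $O$ is large and $E\subseteq\Gb$ is finite, then $O\setminus E$ contains the closure of a large set. By compactness of $\Gb\times\Gb$, we obtain $r>0$ and finitely many large sets such that the union of any two $r$-balls is at distance at least $r$ from one of them.

Fix one of these sets $O$, and fix $k$. We claim that for all large $n$, and every $E\subseteq\Gamma$ with $|E|<k$, the points $w_n$ and $w'_{n+1}$ are joined with probability greater than $1-\varepsilon$ by a path which avoids $E$ and stays in the open $r$-neighborhood of $O$. If not, some sequence of counterexamples $E_n$ converges to a finite set $E\subseteq\Gb$. Take a large set $O'$ with closure in $O\setminus E$. Take $\eta<r/2$ such that the $2\eta$-neighborhood of $O'$ misses $E_n$ for large $n$, and let $\eta'\le\eta$ be given by Lemma~\ref{lem:paths}. Since $O'$ is connected, any two elements of $\Gamma$ in its open $\eta'/3$-neighborhood are joined by a chain of such elements, with steps less than $\eta'$. They are therefore joined by a path in its $2\eta$-neighborhood. For large $n$, both $w_n$ and $w'_{n+1}$ lie in the $\eta'/3$-neighborhood with probability greater than $1-\varepsilon$. This contradiction proves the claim.

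The claim gives the lemma without the bound on the length. The probability of a connection of length at most $\ell$ is continuous in $A$ and increases with $\ell$. By compactness of the family of $(r,k)$-sparse sets, one value of $\ell$ works for all of them.
\end{proof}

\subsection{A coisoperimetric inequality}

We now assume in addition that $\Gamma$ is finitely presented. A \emph{$1$-cochain} is a function $u$ on the set $\Gamma\times S$ of edges, and its integral along a path is the sum of its values on the steps. The coboundary operators are
\[\delta f(\gamma,s)=f(\gamma s)-f(\gamma),\qquad \delta u(\gamma,s,t)=u(\gamma,s)+u(\gamma s,t)-u(\gamma,st),\]
where $s,t,st\in S$. We call $(\gamma,s,t)$ a triangle.

\begin{prop}\label{prop:coiso}
There is a constant $C$ such that, for every finitely supported integral $1$-cochain $u$, there is an integral $1$-cochain $v$ with $\delta v=\delta u$ and $|\supp v|\le C\,|\supp\delta u|$.
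\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:avoid} with $\varepsilon=1/(4|S|)$ and some $k\ge 2|S|C_r$. We may assume that $u$ has the smallest support among the integral cochains with its coboundary. Let $A$ be the set of initial vertices of the edges in $\supp u$.

Choose $R$ so that any two paths from $\gamma$ with a common endpoint and of length at most $n+\ell+1$ are homotopic through triangles based within word distance $R$ of $\gamma$. Call $\gamma$ \emph{good} if $\delta u$ vanishes on these triangles and $\gamma^{-1}A$ is $(r,k)$-sparse. Let $I_n(\gamma)$ be the integral of $u$ along $\gamma w_0,\dots,\gamma w_n$, and define $I'_n(\gamma)$ in the same way using $w'$. Let $-f(\gamma)$ be a most likely value of $I_n(\gamma)$. The function $f$ has finite support.

If $\gamma$ is good, then $I_n(\gamma)=I'_{n+1}(\gamma)$ with probability greater than $1-\varepsilon$, because $u$ vanishes along paths avoiding $A$. Conditioning on $w'_1=s$, we get
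\[\PP\big(I_n(\gamma)=u(\gamma,s)+I'_n(\gamma s)\big)>3/4.\]
Two independent integral variables which agree with probability greater than $3/4$ have a unique most likely value, and it is the same for both. Hence $u(\gamma,s)=\delta f(\gamma,s)$.

So $u-\delta f$ is supported on edges issued from vertices that are not good. By minimality and Lemma~\ref{lem:magic}, there is a constant $C'$ such that
\[|\supp u|\le |S|\,C_r|A|/k+C'|\supp\delta u|\le\tfrac12|\supp u|+C'|\supp\delta u|.\qedhere\]
\end{proof}

\section{Background on couplings}

All maps between measure spaces are measurable, and identities hold almost everywhere. A \emph{self-coupling} of $\Gamma$ is a standard $\sigma$-finite measure space $(\Omega,m)$ with commuting, free, measure-preserving left and right actions of $\Gamma$, which have fundamental domains $U$ and $V$ respectively, both of finite measure. We always normalize $m(U)=1$, and we call $m(V)$ the \emph{index}. A map is \emph{equivariant} if it is so for both actions. A map $\phi$ from $\Omega$ to a left $\Gamma$-space is \emph{left-equivariant} if $\phi(a\omega)=a\phi(\omega)$, and \emph{right-equivariant} if $\phi(\omega\gamma)=\gamma^{-1}\phi(\omega)$.

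Exchanging the two actions gives the \emph{opposite} coupling, and inverts the index. The \emph{composition} $\Omega_1\times_\Gamma\Omega_2$ is the quotient of $\Omega_1\times\Omega_2$ by $(\omega_1,\omega_2)\sim(\omega_1b,b^{-1}\omega_2)$. It has $U_1\times U_2$ as a left fundamental domain, and its index is the product of the two indices.

The right action on $L^2(\Omega)$ is a multiple of the regular representation. Since $\Gamma$ is nonamenable, the operator $\mathsf{P}g(\omega)=|S|^{-1}\sum_sg(\omega s)$ has norm $\lambda<1$, and $\lambda$ does not depend on $\Omega$.

\begin{lemma}\label{lem:factor}
Assume that $\Gamma$ has no nontrivial finite normal subgroup. Let $\Omega\to\Omega'$ be an equivariant map from a self-coupling to a standard Borel space. If the image measure is $\sigma$-finite, then it makes $\Omega'$ a self-coupling.
\end{lemma}

\begin{proof}
The conditional expectations $u,v$ of $1_U,1_V$ satisfy $\sum_au(a\omega')=\sum_bv(\omega'b)=1$. Considering their maxima along orbits, we see that both actions on $\Omega'$ have finite stabilizers and Borel transversals.

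The left stabilizer of the image of $\omega$ is a function on $\Omega/\Gamma$. Its distribution is a finite, conjugation-invariant measure on the countable set of finite subgroups of $\Gamma$. Every nontrivial conjugacy class of $\Gamma$ is infinite \cite{DGO}, so this stabilizer is trivial. The same holds on the right. The transversals are thus fundamental domains, of measures $\int u=m(U)$ and $\int v=m(V)$.
\end{proof}

\subsection{The harmonic map of a coupling}

The next lemma is a form of Furstenberg's construction of boundary maps.

\begin{lemma}\label{lem:harmonic}
Every self-coupling has a unique left-equivariant map $h:\Omega\to\Prob(M)$ such that $h(\omega)=|S|^{-1}\sum_sh(\omega s)$. Its values are non-atomic. If $F:\Omega\to\Gamma$ is left-equivariant, then the law of $F(\omega w_n)$ converges to $h(\omega)$ in $\Prob(\Gb)$, in measure on every set of finite measure.
\end{lemma}

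\begin{proof}
The left-equivariant maps to $\Prob(M)$ form a weak-$\ast$ compact convex set, so averaging over $S$ has a fixed point $h$.

Let $\alpha(\omega)$ be the largest mass of an atom of $h(\omega)$. This function is subharmonic on the probability space $\Gamma\backslash\Omega$, hence invariant. Where $\alpha>0$, the finite set of atoms of mass $\alpha$ is then right-invariant. Integrating the uniform measure on this set over $\Omega/\Gamma$ gives a finite invariant measure on $M$, which must vanish. So $\alpha=0$.

Take $U=F^{-1}(1)$. For each $a\in\Gamma$ we have $\langle\mathsf{P}^n1_{aU},1_U\rangle\le\lambda^n$. So $a_n=F(\omega w_n)$ tends to infinity in probability, for $\omega\in U$. The random non-atomic measure $a_n^{-1}h(\omega w_n)$ has a law which does not depend on $n$. Hence $h(\omega w_n)(\psi)-\psi(a_n)$ tends to $0$ in probability, for every $\psi\in C(\Gb)$. The expectation of $h(\omega w_n)$ over the walk is $h(\omega)$. This proves the convergence on $U$, and then on its translates. Uniqueness follows.
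\end{proof}

\subsection{Elementary subgroups, after Adams}\label{sec:elementary}

Fix a self-coupling $\Omega$. In this subsection, $Q$ is an infinite subgroup of $\Gamma$, acting on the left. A \emph{$Q$-map} is a map on $\Omega$ which is $Q$-invariant and right-equivariant. For instance, if $B\subseteq\Omega$ is $Q$-invariant, then
\[A_B(\omega)=\{\gamma\in\Gamma:\omega\gamma\in B\}\]
is a $Q$-map. We use this notation for arbitrary subsets $B$ as well. We say that $Q$ is \emph{elementary} if there is a $Q$-map to the nonempty finite subsets of $M$. The use of such maps, and of maximal ones, goes back to Adams \cite{Ada}, see also \cite{Kid}.

We will use the following observation several times.
\begin{itemize}
\item[$(\ast)$] The value of a $Q$-map $D$ to the subsets of $\Gamma$ is almost everywhere empty or infinite.
\end{itemize}
Indeed, the set where $1\in D(\omega)$ and $|D(\omega)|=j$ is $Q$-invariant and has measure at most $j\,m(V)$. As $Q$ is infinite and has a fundamental domain, this set is null.

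\begin{lemma}\label{lem:parabolic}
If $Q$ is elementary and nonamenable, then there is a $Q$-map $\Omega\to\Pi$.
\end{lemma}

\begin{proof}
Let $L$ be a $Q$-map to the nonempty finite subsets of $M$. Fix a Lipschitz function $\psi\ge 0$ which vanishes near $0$, and such that $\psi(\rho_\gamma(x,y))=1$ whenever $x\ne y$ and $\gamma\in[x,y]$. For $x\in\Gamma$ and $\xi\in M\setminus\Pi$, let $\mu_n(x,\xi)\in\Prob(\Gamma)$ be proportional to the weights
\[\gamma\longmapsto\psi(\rho_\gamma(x,\xi))\,1_{d(x,\gamma)\le n}.\]
The total weight tends to infinity, since $[x,\xi]$ meets $\Gamma$ infinitely often. By \eqref{eq:visual}, replacing $x$ by $x'$ changes the weights by an amount which is bounded in $\ell^1$, independently of $n$. So $\|\mu_n(x,\xi)-\mu_n(x',\xi)\|_1\to 0$.

Let $F':\Omega\to\Gamma$ be right-equivariant. Where $L(\omega)\not\subseteq\Pi$, let $g_n(\omega)$ be the average of $\mu_n(F'(\omega),\xi)(\{1\})$ over $\xi\in L(\omega)\setminus\Pi$. Put $g_n=0$ elsewhere. The sum of $g_n$ over each right orbit of the first kind is $1$. Dominated convergence on $V$ shows that the $g_n$ are asymptotically $Q$-invariant in $L^1(\Omega)$. Since $Q$ is nonamenable and has a fundamental domain, they vanish. So $L\subseteq\Pi$.

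If $|L(\omega)|\ge 2$, then the elements of $\Gamma$ which lie on geodesics between points of $L(\omega)$ form a nonempty finite set. By $(\ast)$ this almost never happens.
\end{proof}

\begin{lemma}\label{lem:sparse}
Let $Q$ be amenable or elementary. Let $B\subseteq\Omega$ be $Q$-invariant, with $m(Q\backslash B)<\infty$. Then the set $\caln$ of all $\omega$ such that $A_B(\omega)$ is not $(r,k)$-sparse satisfies
\[m(Q\backslash\caln)\le\frac{C_r}{k}\,m(Q\backslash B).\]
\end{lemma}

\begin{proof}
First let $Q$ be amenable. Let $B_0$ and $\caln_0$ be fundamental domains for $Q$ in $B$ and $\caln$. For a finite set $\Phi\subseteq Q$, let $\caln(\Phi)$ be the set where $A_{\Phi B_0}$ is not $(r,k)$-sparse. The sets $A_{\Phi B_0}(\omega)$ are finite. Integrating Lemma~\ref{lem:magic} over $V$ gives $m(\caln(\Phi))\le C_r|\Phi|\,m(B_0)/k$. For a finite set $E\subseteq Q$, the sets $q(\caln_0\cap\caln(E))$ with $qE\subseteq\Phi$ are disjoint and lie in $\caln(\Phi)$. Taking F\o lner sets for $\Phi$, we get $m(\caln_0\cap\caln(E))\le C_r\,m(B_0)/k$. These sets exhaust $\caln_0$ as $E$ grows.

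Now let $Q$ be nonamenable, and let $o:\Omega\to\Pi$ be given by Lemma~\ref{lem:parabolic}. We work in $Q\backslash\Omega$, where the right action preserves the measure. The set $\Omega_0=\{\omega:1\in\Gamma_{o(\omega)}\}$ meets every right orbit. For $\eta>0$ we have
\[\int_{Q\backslash\Omega_0}\#\{\gamma\in A_B(\omega):\rho(o(\omega),\gamma)\ge\eta\}=\int_{Q\backslash B}\#\{\gamma\in\Gamma_{o(\omega)}:\rho_\gamma(o(\omega),1)\ge\eta\}.\]
The second integrand is bounded. Indeed, the elements it counts lie near the ray $[1,o(\omega)]$, and the Busemann function of $o(\omega)$ is almost constant on them. So $A_B(\omega)$ has no accumulation point other than $o(\omega)$. Let $T_\omega$ be given by Lemma~\ref{lem:magic}, and extend it by zero to $\Gamma\times\Gamma$. By equivariance,
\[m(Q\backslash\caln)\le\int_{Q\backslash\Omega}\sum_yT_\omega(1,y)=\int_{Q\backslash B}\sum_\gamma T_\omega(\gamma,1)\le\frac{C_r}{k}\,m(Q\backslash B).\qedhere\]
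\end{proof}

\begin{prop}\label{prop:elementary}
Every subgroup of $\Gamma$ which belongs to $\cale$ is elementary.
\end{prop}

\begin{proof}
For an infinite subgroup $Q$, let $L_Q(\omega)\subseteq M$ be the set of accumulation points of $A(\omega)=A_{QV}(\omega)$. This is a $Q$-map, its values are nonempty by $(\ast)$, and it increases with $Q$. Suppose that $Q$ is amenable or elementary. By Lemma~\ref{lem:sparse}, for each $r$ the set $A(\omega)$ is almost surely $(r,k)$-sparse for some $k$. Hence $|L_Q|\le 2$. In particular, infinite amenable subgroups are elementary.

We claim that, for any infinite $Q$, every $Q$-map $L$ to finite subsets of $M$ is contained in $L_Q$. Let $\xi\in L(\omega)\setminus L_Q(\omega)$. Then $b_\xi(\gamma,1)$ tends to $+\infty$ along $A(\omega)$. So for a large uniform constant $C$, the set
\[\{\gamma\in A(\omega):b_\xi(\gamma,\gamma')\le C\text{ for all }\gamma'\in A(\omega)\}\]
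is finite and nonempty. The union of these sets over all such $\xi$ is a $Q$-map, and $(\ast)$ proves the claim.

It follows that $L_Q=L_{Q''}$ whenever $Q$ is elementary and $Q''\subseteq Q$ is an infinite subgroup. If $Q,Q'$ are elementary with infinite intersection, then $L_Q=L_{Q'}$, and so $\langle Q,Q'\rangle$ is elementary. Suppose that $Q$ is elementary and that $Q''=Q\cap gQg^{-1}$ is infinite. Then $\omega\mapsto L_Q(g^{-1}\omega)$ is a $Q''$-map, so it is contained in $L_Q$. The same applies to $g^{-1}$. Thus $L_Q$ is $g$-invariant, and $\langle Q,g\rangle$ is elementary.
\end{proof}

\section{Measure equivalence rigidity}

In this section $\Gamma$ satisfies all the assumptions of Theorem~\ref{main}. A bound is called \emph{uniform} if it does not depend on the self-coupling. We will prove the following statement.

\begin{theo}\label{theo:taut}
The group $\Gamma$ is a lattice in a locally compact second countable group $G$ such that
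\begin{enumerate}[(1)]
\item every self-coupling of $\Gamma$ has an equivariant map to $G$;
\item the Dirac mass at $1$ is the only probability measure on $G$ which is invariant under conjugation by $\Gamma$.
\end{enumerate}
\end{theo}

Theorem~\ref{main} follows by the argument of Furman \cite{Fur}, in the form given in \cite{BFS1}. We recall it.

\begin{proof}[Proof of Theorem~\ref{main} from Theorem~\ref{theo:taut}]
Finite extensions of lattices in $G$ are measure equivalent to $\Gamma$. Conversely, let $\Omega$ be a coupling, with $\Gamma$ acting on the left and $\Lambda$ on the right. Applying (1) to $(\Omega\times\Omega)/\Lambda$, we get a $\Lambda$-invariant map $\Psi:\Omega\times\Omega\to G$ with $\Psi(a\omega,b\omega')=a\Psi(\omega,\omega')b^{-1}$. The product
\[\Psi(\omega_1,\omega_2)\Psi(\omega_2,\omega_3)\Psi(\omega_1,\omega_3)^{-1}\]
is defined on the finite measure space $(\Omega\times\Gamma\backslash\Omega\times\Gamma\backslash\Omega)/\Lambda$, and the remaining action of $\Gamma$ conjugates it. By (2) it is trivial. For a generic $\omega_3$, the map $\Phi=\Psi(\cdot,\omega_3)$ is thus left-equivariant and satisfies $\Psi(\omega_1,\omega_2)=\Phi(\omega_1)\Phi(\omega_2)^{-1}$. By $\Lambda$-invariance of $\Psi$, the element $\sigma(g)=\Phi(\omega)^{-1}\Phi(\omega g)$ does not depend on $\omega$. This defines a homomorphism $\sigma:\Lambda\to G$.

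As $\Gamma$ is discrete, the $\Phi$-preimages of compact sets have finite measure. Take a set $E$ of positive measure in a fundamental domain of $\Lambda$, with $\Phi(E)$ contained in a compact set $K_0$. For compact $K$, the sets $Eg$ with $\sigma(g)\in K$ are disjoint and lie in $\Phi^{-1}(K_0K)$, so there are finitely many of them. Hence $\sigma$ has finite kernel and discrete image. Finally, $\Phi$ yields a finite $\Gamma$-invariant measure on $G/\sigma(\Lambda)$. Its average over $G/\Gamma$ is $G$-invariant.
\end{proof}

\subsection{Cocycles without integrability}

A \emph{bundle} consists of a probability measure-preserving right $\Gamma$-space $(Y,\mu)$, a standard Borel space $\Omega$ with a free right action admitting a Borel fundamental domain $V$, and a $\Gamma$-map $p:\Omega\to Y$ with countable fibers. It carries the measure $m(E)=\int|E\cap p^{-1}(y)|\,d\mu(y)$. A self-coupling is a bundle over $\Gamma\backslash\Omega$, whose fibers are the left orbits.

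For a function $f$ on $\Omega$, let $\|f\|_y$ be its $\ell^2$-norm on the fiber over $y$. We say that $f$ is \emph{fiberwise $\ell^2$} if this norm is finite almost everywhere. A \emph{$1$-cochain on $\Omega$} is a family $u=(u_s)_{s\in S}$ of functions. On each right orbit it gives a cochain $u^\omega(\gamma,s)=u_s(\omega\gamma)$, and $\delta$ is defined orbit by orbit.

If $D\subseteq\Omega$ meets almost every fiber in a finite set, and $m(E)<\infty$, then
\begin{equation}\label{eq:decay}
m(\{\omega\in E:\omega\gamma\in D\})\longrightarrow 0\quad\text{as }\gamma\to\infty.
\end{equation}
To see this, we may assume that $p$ is injective on $E$ and that the translates $E\gamma$ are disjoint. The measure in question is then $\mu(p(E\gamma\cap D))$, and almost every $y$ lies in only finitely many of the sets $p(E\gamma\cap D)$. In particular, if $f$ is fiberwise $\ell^2$, then $f(\omega\gamma)$ tends to $0$ in measure on $E$.

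The next lemma relies on the usual cutting argument with von Neumann dimension, for which we refer to \cite{Luc}.

\begin{lemma}\label{lem:vanishing}
Let $u$ be a fiberwise $\ell^2$ cochain on a bundle, with $\delta u=0$. Then $u=\delta f$ for a fiberwise $\ell^2$ function $f$.
\end{lemma}

\begin{proof}
Let $\mathcal{M}=L^\infty(Y)\rtimes\Gamma$. The bundle embeds in $Y\times\Gamma\times\mathbb{N}$, so $L^2(\Omega)$ is a Hilbert $\mathcal{M}$-module. An operator which commutes with $\mathcal{M}$ acts fiber by fiber. It therefore acts on fiberwise $\ell^2$ functions, and it commutes with $\delta$.

Let $Y_n=\{y:\sum_s\|u_s\|_y>n\}$. Let $\mathcal{K}_n$ be the closed submodule generated by the $|S|$ vectors $1_{Y_n}u_s/(1+\|u_s\|_y)$. These submodules decrease, and $\dim_{\mathcal{M}}\mathcal{K}_n\le|S|\mu(Y_n)\to 0$. So the projections $q_n$ onto $\mathcal{K}_n^\perp$ increase to the identity. The function $q_nu_s$ vanishes over $Y_n$, and has norm at most $n$ on the other fibers. Thus $q_nu$ is a cocycle with values in $L^2(\Omega)$.

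This representation is a multiple of the regular one. As $\Gamma$ is nonamenable and $\bone(\Gamma)=0$, there is a unique $f_n\in L^2(\Omega)$ with $q_nu=\delta f_n$. Uniqueness gives $q_nf_{n+1}=f_n$, so $\|f_n\|_y$ increases with $n$. Since $\big|\|f_n\|_{ys}-\|f_n\|_y\big|\le\|u_s\|_y$, the set $Y_\infty$ where it tends to infinity is invariant. The vectors $1_{Y_\infty}f_n/(1+\|f_n\|_y)$ are almost invariant in $L^2(\Omega)$, and their squared norms tend to $\mu(Y_\infty)$. By nonamenability, $\mu(Y_\infty)=0$. So $f_n$ converges in almost every fiber, and its limit $f$ satisfies $\delta f=u$.
\end{proof}

\begin{lemma}\label{lem:primitive}
Let $u$ be an integral $1$-cochain on a bundle, with finite support in almost every fiber. Assume that $\delta u^\omega$ has finite support for almost every $\omega$. Then for almost every $\omega$, there is a finitely supported integral cochain with the same coboundary as $u^\omega$.
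\end{lemma}

\begin{proof}
There are only countably many finitely supported integral $2$-cochains. So it suffices to treat a set $E\subseteq V$ of positive measure on which $p$ is injective and $\delta u^\omega=c$ is constant. Let $\PP$ be the normalized measure on $E$.

The space $E\times E\times\Gamma$ is a bundle over $Y\times Y$, with projection $(\omega,\omega',\gamma)\mapsto(p(\omega)\gamma,p(\omega')\gamma)$. On it, the cochain $u^\omega-u^{\omega'}$ is closed and has finite support in almost every fiber. By Lemma~\ref{lem:vanishing}, we can write $u^\omega-u^{\omega'}=\delta f^{\omega,\omega'}$ with $f$ fiberwise $\ell^2$. By \eqref{eq:decay}, there is a finite set $D\subseteq\Gamma$ such that for $\gamma\notin D$ and $s\in S$,
\[\PP\big(u^\omega(\gamma,s)\neq 0\big)<\tfrac1{10},\qquad (\PP\otimes\PP)\big(|f^{\omega,\omega'}(\gamma)|\ge\tfrac12\big)<\tfrac1{20}.\]

For each $\gamma$, fix a path from $\gamma$ to a vertex $\gamma^*\notin D$, of length zero if $\gamma\notin D$. Let $g^\omega(\gamma)$ be the integral of $u^\omega$ along it, and put $\tilde u^\omega=u^\omega+\delta g^\omega$. For an edge $e=(\gamma,s)$ we have
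\[\tilde u^\omega(e)-\tilde u^{\omega'}(e)=f^{\omega,\omega'}((\gamma s)^*)-f^{\omega,\omega'}(\gamma^*).\]
The left side is an integer, so it vanishes with probability greater than $9/10$. By independence, there is an integer $v(e)$ such that $\PP(\tilde u^\omega(e)=v(e))>9/10$.

For each triangle, $\tilde u^\omega$ agrees with $v$ on all three sides with positive probability. Hence $\delta v=c$. Moreover $v(e)=0$ when both ends of $e$ are outside $D$, so $v$ has finite support.
\end{proof}

\subsection{A uniform estimate outside the cusps}

For a self-coupling $\Omega$ with harmonic map $h$, and for $r>0$, put
\[W_r(\omega)=(h(\omega)\otimes h(\omega))\{(\xi,\eta):\rho(\xi,\eta)\ge r\}.\]

\begin{prop}\label{prop:thick}
For every $r>0$, the norm of $W_r$ in $L^2(\Omega)$ is uniformly bounded.
\end{prop}

The functions $j_t$ in the proof are integral versions of the quasi-cocycles which produce bounded cohomology classes in negative curvature, compare \cite{MMS,Ham}.

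\begin{proof}
By compactness, it suffices to bound the function $W(\omega)=h(\omega)(B)\,h(\omega)(B')$, where $B,B'$ are open balls of radius $r/8$ in $\Gb$ whose centers are at distance at least $r$.

\emph{Step 1: a cochain.} For $t\in[r/8,r/4]$, let $\alpha_t,\alpha'_t$ be the indicator functions of the open balls of radius $t$ with the same centers. Put
\begin{align*}
j_t(x,y)&=\alpha_t(x)\alpha'_t(y)-\alpha'_t(x)\alpha_t(y),\\
\delta j_t(x,y,z)&=j_t(x,y)+j_t(y,z)-j_t(x,z).
\end{align*}
The function $j_t(x,y)$ vanishes unless $\rho(x,y)\ge r/2$. The function $\delta j_t$ vanishes as soon as $(\alpha_t,\alpha'_t)$ takes the same value at two of the three points. For given $x,y$, the set of $t$ for which these values differ has length at most $2\rho(x,y)$. By Lemma~\ref{lem:triples}, the average over $t$ of $\sum_a|\delta j_t(ax,ay,az)|$ is bounded by a constant $C_0$.

Replace $\Omega$ by its product with $[r/8,r/4]$, with normalized Lebesgue measure and trivial actions. Thus $t$ becomes an invariant function on $\Omega$. Fix a left-equivariant map $F:\Omega\to\Gamma$ which does not depend on $t$, and put
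\[u_s(\omega)=j_t(F(\omega),F(\omega s)),\qquad K_{\gamma,\gamma'}(\omega)=\delta j_t(F(\omega),F(\omega\gamma),F(\omega\gamma')).\]
Summing along left orbits gives $\|K_{\gamma,\gamma'}\|_1\le C_0$ for all $\gamma,\gamma'$. By \eqref{eq:visual}, the cochain $u$ has finite support in each left orbit. The components of $\delta u$ are the functions $K_{s,ss'}$. They are integer-valued and integrable, so $\delta u$ has finite support in almost every right orbit.

We apply Lemma~\ref{lem:primitive} and Proposition~\ref{prop:coiso} to $\delta u^\omega$ for $\omega\in V$, making one choice for each of its countably many values. This gives an integral cochain $v$ on $\Omega$ with $\delta v=\delta u$ and $\sum_sm(\supp v_s)\le C_1$, where $C_1$ is uniform. In particular $v$ has finite support in almost every left orbit. By Lemma~\ref{lem:vanishing}, we have $u=v+\delta f$ with $f$ fiberwise $\ell^2$.

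\emph{Step 2: integration along random walks.} Fix $\omega$ and $n$, and put $x_i=F(\omega w_i)$. Let $s_i$ be the $i$th step of the walk. Call the walk \emph{clean} if
\[v_{s_i}(\omega w_{i-1})=0\quad\text{and}\quad\delta j_t(x_{i-1},x_i,x_n)=0\qquad(1\le i\le n).\]
For a clean walk, telescoping gives
\[j_t(x_0,x_n)=\sum_ij_t(x_{i-1},x_i)=f(\omega w_n)-f(\omega).\]
Let $g_k(\omega)$ be the probability that $v_{s_1}(\omega)\ne 0$ or $K_{w_1,w_{k+1}}(\omega)\neq 0$. Then $\|g_k\|_2^2\le\|g_k\|_1\le C_0+C_1$. By the Markov property, the probability that the walk is not clean is at most
\[E_n=\sum_{i=1}^n\mathsf{P}^{i-1}g_{n-i},\qquad\text{and}\qquad\|E_n\|_2\le\frac{\sqrt{C_0+C_1}}{1-\lambda}.\]
Likewise, the function $E'_n(\omega)=\PP(K_{w_n,w'_n}(\omega)\neq 0)$ satisfies $\|E'_n\|_2\le\sqrt{C_0}$.

Put $x'_n=F(\omega w'_n)$. Suppose that both walks are clean, that $K_{w_n,w'_n}(\omega)=0$, and that $|f|<1/2$ at $\omega w_n$ and $\omega w'_n$. Then the integer $j_t(x_n,x'_n)=f(\omega w'_n)-f(\omega w_n)$ is zero. Since $j_t=1$ on $B\times B'$, we obtain
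\[\PP(x_n\in B)\,\PP(x'_n\in B')\le 2E_n(\omega)+E'_n(\omega)+2\,\PP\big(|f(\omega w_n)|\ge\tfrac12\big).\]
By \eqref{eq:decay} and Lemma~\ref{lem:harmonic}, there is a subsequence along which, for almost every $\omega$, the last term tends to $0$ and the law of $x_n$ tends to $h(\omega)$. Along it, $W\le\liminf(2E_n+E'_n)$. Fatou's lemma concludes the proof.
\end{proof}

\subsection{Excursions into the cusps}

We first record some properties of barycenters. For $\nu\in\Prob(M)$ and $\pi\in\Pi$, let $q_L(\nu,\pi)$ be the $\nu\otimes\nu$-measure of the set of pairs joined by some geodesic which reaches depth $L$ in $H_\pi$. Thus $q_1$ measures the pairs joined by a geodesic which meets $H_\pi$. Put $c_0=1/(9|S|)$.

\begin{lemma}\label{lem:center}
There are constants $C,D_1$ and, for each non-atomic $\nu\in\Prob(M)$, a nonempty set of vertices of $X$ called its \emph{centers}, depending on $\nu$ in a Borel and equivariant way, with the following properties. Write $\theta(\nu,a)=(\nu\otimes\nu)\{(\xi|\eta)_a\le D_1\}$.
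\begin{enumerate}[(1)]
\item If $z,z'$ are centers of $\nu,\nu'$ and $\nu'\le|S|\nu$, then $\theta(\nu,a)\ge c_0$ for every vertex $a\in[z,z']$.
\item For $\varepsilon>0$, the number of $\pi$ with $q_1(\nu,\pi)\ge\varepsilon$ is at most $C+C\varepsilon^{-2}\sum_{a\in\Gamma}\theta(\nu,a)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a large integer $D$. Call $z$ a center of $\nu$ if $\nu\{\xi:(x|\xi)_z<D\}\ge 1/3$ for every $x\in X\cup M$. We check that centers exist. The function $z\mapsto\int b_\xi(z,1)\,d\nu(\xi)$ tends to infinity with $z$, because $\nu$ has no atom. If $z$ minimizes it and $d(z,y)=D$, then $\int(y|\xi)_z\,d\nu(\xi)\le D/2+O(1)$. If $(x|\xi)_z\ge D$ and $y$ is on $[z,x]$, then $(y|\xi)_z\ge D-O(1)$. So $z$ is a center, provided $D$ is large enough.

(1) At least a third of all pairs satisfy $(\xi|\eta)_z<D$. This settles the case where $d(z,z')\le 10D$. Otherwise, consider the pairs with $(z'|\xi)_z<D$ and $(z|\eta)_{z'}<D$. They have $\nu\otimes\nu$-measure at least $c_0$, and the geodesics $[\xi,\eta]$ pass at bounded distance from every point of $[z,z']$.

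(2) Let $z$ be a center. Boundedly many horoballs lie within $10D$ of $z$. Let $H_\pi$ be another one, with $q_1(\nu,\pi)\ge\varepsilon$, and let $a$ be a point of $\Gamma_\pi$ nearest to $z$. If $[\xi,\eta]$ meets $H_\pi$, then $[z,\xi]$ or $[z,\eta]$ passes near $H_\pi$, and hence near $a$ by quasiconvexity. So the points $\xi$ such that $[z,\xi]$ passes near $a$ have mass at least $\varepsilon/2$. For such a point, and for $\eta$ with $(a|\eta)_z<D$, the geodesic $[\xi,\eta]$ passes near $a$. Hence $\theta(\nu,a)\ge\varepsilon/6$ if $D_1$ is large. Each $a\in\Gamma$ lies in $|\calp|$ peripheral cosets, and the bound follows.
\end{proof}

For a self-coupling, put $\Theta(\omega)=\sum_{a\in\Gamma}\theta(h(\omega),a)^2$. By \eqref{eq:visual}, there is $r>0$ with $\theta(h(\omega),a)\le W_r(a^{-1}\omega)$. So Proposition~\ref{prop:thick} gives a uniform bound on $\int_U\Theta\,dm$.

\begin{prop}\label{prop:cusp}
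For every $\varepsilon_0>0$ there is a uniform $L$ such that, for all $\omega\in U$ outside a set of measure at most $\varepsilon_0$, we have $q_L(h(\omega),\pi)<c_0$ for every $\pi\in\Pi$.
\end{prop}

\begin{proof}
It suffices to treat one orbit $\Gamma\pi$, where the stabilizer of $\pi$ is $P\in\calp$. Put $\varepsilon=c_0/4$ and
\[B=\{\omega\in\Omega:q_1(h(\omega),\pi)\ge\varepsilon\}.\]
This set is $P$-invariant. The measure of $P\backslash B$ is the integral over $U$ of the number of $\pi'\in\Gamma\pi$ with $q_1(h(\omega),\pi')\ge\varepsilon$. It is uniformly bounded by Lemma~\ref{lem:center}(2).

Let $r$ be given by Lemma~\ref{lem:avoid} for $\varepsilon$. The group $P$ is elementary by Proposition~\ref{prop:elementary}. So Lemma~\ref{lem:sparse} provides a uniform $k$ such that $A_B(\omega)$ is $(r,k)$-sparse outside a $P$-invariant set $\caln$ with $m(P\backslash\caln)\le\varepsilon_0$. Then $m(U\cap\Gamma\caln)\le\varepsilon_0$, and it remains to bound $q_L(h(\omega),\pi)$ for $\omega\notin\caln$. Let $n,\ell$ be given by Lemma~\ref{lem:avoid} for this $k$.

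Write $\xi\sim\eta$ if no geodesic between $\xi$ and $\eta$ meets $H_\pi$. For each $\gamma\notin A_B(\omega)$, Fubini's theorem gives a point $x_\gamma\in M$ with
\[h(\omega\gamma)\{\xi:\xi\not\sim x_\gamma\}<\varepsilon.\]
Suppose that $\gamma$ and $\gamma s$ are both outside $A_B(\omega)$. Since $h(\omega\gamma s)\le|S|\,h(\omega\gamma)$ and $(|S|+1)\varepsilon<1$, there is a point $\xi$ with $x_\gamma\sim\xi\sim x_{\gamma s}$.

Now run the two walks, and then draw $\xi$ from $h(\omega w_n)$ and $\eta$ from $h(\omega w'_{n+1})$ independently. By harmonicity, $(\xi,\eta)$ has law $h(\omega)\otimes h(\omega)$. With probability at least $1-3\varepsilon$, the points $w_n,w'_{n+1}$ are joined by a path of length at most $\ell$ outside $A_B(\omega)$, and moreover $\xi\sim x_{w_n}$ and $\eta\sim x_{w'_{n+1}}$. In that case $\xi$ and $\eta$ are joined by a chain of at most $2\ell+2$ geodesics which avoid $H_\pi$. By thinness of ideal polygons, every geodesic from $\xi$ to $\eta$ then stays at depth less than $L$ in $H_\pi$, where $L$ depends only on $\ell$. Hence $q_L(h(\omega),\pi)\le 3\varepsilon<c_0$.
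\end{proof}

\subsection{Tightness}

A \emph{marking} of a self-coupling is a pair of maps $F,F':\Omega\to\Gamma$, the first left-equivariant and the second right-equivariant. We then take $U=F^{-1}(1)$ and $V=F'^{-1}(1)$. We define $F_\omega,F'_\omega\in\Gamma^\Gamma$ by
\[F_\omega(\gamma)=F(\omega\gamma),\qquad F'_\omega(a)=F'(a^{-1}\omega).\]

\begin{prop}\label{prop:tight}
Every self-coupling has index $1$. Moreover, one can mark all self-couplings so that the laws of $(F_\omega,F'_\omega)$, for $\omega\in U$, form a tight family of measures on $\Gamma^\Gamma\times\Gamma^\Gamma$.
\end{prop}

\begin{proof}
Throughout, tightness refers to the family of all self-couplings.

\emph{Step 1: $F_\omega$ is tight on $U$.} Choose left-equivariantly a center $z(\omega)$ of $h(\omega)$, and an element $F(\omega)\in\Gamma$ nearest to it. Outside a subset of $U$ of arbitrarily small measure, $\Theta(\omega)$ is uniformly bounded and the conclusion of Proposition~\ref{prop:cusp} holds. For such an $\omega$ and for $s\in S$, every vertex $a$ of $[z(\omega),z(\omega s)]$ satisfies $\theta(h(\omega),a)\ge c_0$, by Lemma~\ref{lem:center}(1). So this segment contains at most $\Theta(\omega)/c_0^2$ elements of $\Gamma$, and its vertices have depth at most $L+D_1+O(1)$. Its length is therefore uniformly bounded, and so is $d(F(\omega),F(\omega s))$. By invariance of the measure on $\Gamma\backslash\Omega$, each $F_\omega(\gamma)$ is tight on $U$.

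We choose $F'$ by the same procedure in the opposite coupling. Then for each $a$, the right-invariant function $d(F'_\omega(1),F'_\omega(a))$ is tight for the normalized measure on $V$.

\emph{Step 2: the multiplicity $N(\omega)=|F_\omega^{-1}(1)|$ is tight on $U$.} The function $N$ is right-invariant and $\int_VN\,dm=m(U)=1$. So the fibers of $F_\omega$ are finite. For $a\in\Gamma$, let $N_a$ be the cardinality of $F_\omega^{-1}(a)$. Let $\nu_a$ be the uniform probability measure on this set, or $0$ if it is empty.

Suppose that $N$ is not tight. We view $N_a$ in $\mathbb{N}\cup\{\infty\}$, and $\nu_a$ as a measure on $\Gb$. By Step~1, along some sequence of couplings the laws of $(F_\omega,(N_a),(\nu_a))$ converge to a law under which $N_1=\infty$ has positive probability. The right action of $\gamma$ on $\Gamma\backslash\Omega$ transforms these data by the continuous map
\[F\mapsto F(\gamma)^{-1}F(\gamma\,\cdot),\qquad N_a\mapsto N_{F(\gamma)a},\qquad\nu_a\mapsto\gamma^{-1}\nu_{F(\gamma)a},\]
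so the limit law is invariant. Let $\Sigma$ be the union of the supports of the restrictions $\nu_a|_M$. It is transformed into $\gamma^{-1}\Sigma$. If $N_1=\infty$, then the probability measure $\nu_1$ gives no mass to $\Gamma$, and so $\Sigma\ne\emptyset$.

Fix $a_1,a_2,a_3\in\Gamma$ and $\eta>0$. Let $\tau$ be the integral of $\max(\rho^{\min}_1-\eta,0)$ against $\nu_{a_1}\otimes\nu_{a_2}\otimes\nu_{a_3}$. In a coupling, the right orbit of $\omega\in U$ meets $U$ in $N(\omega)$ points. By Lemma~\ref{lem:triples}, the sum of $\tau$ over these points is bounded by a constant $C(\eta)$. Hence
\[\int_{U\cap\{N>j\}}\tau\,dm\le C(\eta)/j.\]
This inequality passes to the limit law, so $\tau=0$ when $N_1=\infty$. As the $a_i$ and $\eta$ are arbitrary, $|\Sigma|\le 2$ on that event. Thus the invariant event $1\le|\Sigma|\le 2$ has positive probability. Averaging the uniform measure on $\Sigma$ over it gives a nonzero finite invariant measure on $M$, a contradiction.

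\emph{Step 3: the index.} We have $m(V)\ge\int_UN^{-1}\,dm$, which is bounded below uniformly by Step~2. The indices of self-couplings form a multiplicative group. So they are all equal to $1$.

\emph{Step 4: $F'_\omega$ is tight on $U$.} For a right-invariant set $E$ and $j\ge 1$,
\[m(E\cap U)=\int_{E\cap V}N\,dm\le j\,m(E\cap V)+m(U\cap\{N>j\}).\]
So $d(F'_\omega(1),F'_\omega(a))$ is tight on $U$ for each $a$, and it remains to treat $F'_\omega(1)$. Let $\sigma$ be its law on $U$. For $\gamma\in\Gamma$, the variable
\[F'_\omega(F_\omega(\gamma))=\gamma\, F'\big(F(\omega\gamma)^{-1}\omega\gamma\big)\]
has law $\gamma\sigma$, and its distance to $F'_\omega(1)$ is tight. Hence the restriction to $M$ of any limit of such laws $\sigma$ in $\Prob(\Gb)$ is invariant. It must vanish, which means that these laws are tight.
\end{proof}

\subsection{The semigroup of reduced couplings}

Let $\calh$ be the compact metrizable space of all maps $z:\Gamma\to\Prob(M)$ such that $z(\gamma)=|S|^{-1}\sum_sz(\gamma s)$. It carries the actions $(azb)(\gamma)=a\,z(b\gamma)$. Let $Z\subseteq\calh$ consist of the maps with non-atomic values. By Lemma~\ref{lem:harmonic}, \emph{every self-coupling has exactly one equivariant map to $\calh$}, given by $z_\omega(\gamma)=h(\omega\gamma)$. It takes its values in $Z$. We call it the canonical map, and we write $[\Omega]$ for the image measure.

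The action of $\Gamma$ on distinct triples of $M$ is proper. So there is a continuous function $\chi\ge 0$ on distinct triples whose translates sum to $1$. Extend it by zero, and put $c(z)=\int\chi\,dz(1)^{\otimes 3}$. Then $\sum_ac(az)\le 1$, with equality on $Z$, and $c$ is continuous at every point of $Z$. For $\varphi\in C(\calh)$, it follows that $\bar\varphi(z)=\sum_a\varphi(az)c(az)$ is bounded, and continuous at every point of $Z$. We have
\begin{equation}\label{eq:test}
\int\varphi\, c\,d[\Omega]=\int_U\bar\varphi(z_\omega)\,dm(\omega).
\end{equation}
In particular $c\,[\Omega]$ is a probability measure, which determines $[\Omega]$. So $[\Omega]$ is $\sigma$-finite, and $(Z,[\Omega])$ is a self-coupling by Lemma~\ref{lem:factor}.

Let $\calc$ be the set of all measures $[\Omega]$, with the topology induced by the embedding $m\mapsto cm$ into $\Prob(\calh)$. It is convex, as one sees by taking disjoint unions. Put
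\[m_1*m_2=[(Z,m_1)\times_\Gamma(Z,m_2)].\]
By uniqueness of canonical maps, $[\Omega_1\times_\Gamma\Omega_2]=[\Omega_1]*[\Omega_2]$. So the product is associative, and affine in each variable.

\begin{lemma}\label{lem:compact}
The space $\calc$ is compact, and its product is continuous.
\end{lemma}

\begin{proof}
Let $\mathcal{D}=\Gamma^\Gamma\times\Gamma^\Gamma\times\calh$, with the continuous actions
\[a(F,F',z)b=\big(aF(b\,\cdot),\ b^{-1}F'(a^{-1}\cdot),\ azb\big).\]
The clopen set $\mathcal{D}_0=\{F(1)=1\}$ is a left fundamental domain, and $\{F'(1)=1\}$ is a right one. A marked coupling maps equivariantly to $\mathcal{D}$ by $\omega\mapsto(F_\omega,F'_\omega,z_\omega)$.

Let $(\Omega_n)$ be a sequence of self-couplings, marked as in Proposition~\ref{prop:tight}. After extraction, the resulting probability measures on $\mathcal{D}_0$ converge to a probability measure $\sigma$. It is invariant under the right action on $\mathcal{D}_0=\Gamma\backslash\mathcal{D}$, so its left-invariant extension to $\mathcal{D}$ is invariant on both sides. The right fundamental domain has measure $\sum_a\sigma\{F'(a)=1\}$, which is at most $1$ by Fatou's lemma. We thus obtain a self-coupling $\Omega_\infty$, whose canonical map is the third coordinate. In particular this coordinate lies in $Z$ almost surely. By \eqref{eq:test}, $[\Omega_n]\to[\Omega_\infty]$. This proves compactness.

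Take two sequences $(\Omega^1_n)$ and $(\Omega^2_n)$ which converge in this way. On $U^1_n\times U_n^2$, record the two points of $\mathcal{D}_0$ together with the canonical map of $\Omega^1_n\times_\Gamma\Omega^2_n$. After a further extraction, the laws of these data converge on $\mathcal{D}_0\times\mathcal{D}_0\times\calh$. As above, the limit defines an invariant measure on $(\mathcal{D}\times_\Gamma\mathcal{D})\times\calh$. This measure projects to $\Omega^1_\infty\times_\Gamma\Omega^2_\infty$, so it is a self-coupling. By uniqueness, its last coordinate is the canonical map of $\Omega^1_\infty\times_\Gamma\Omega^2_\infty$. By \eqref{eq:test} again, $[\Omega^1_n]*[\Omega^2_n]\to[\Omega^1_\infty]*[\Omega^2_\infty]$. Every pair of sequences has such a subsequence, so the product is continuous.
\end{proof}

For $m_1,m_2\in\calc$, the canonical map of the composition gives a product $(y,z)\mapsto y\cdot z$ with values in $Z$, defined $m_1\otimes m_2$-almost everywhere. It satisfies $(ayb)\cdot(b^{-1}za')=a(y\cdot z)a'$.

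\begin{lemma}\label{lem:cancel}
Let $m_0,m_1,m_2\in\calc$.
\begin{enumerate}[(1)]
\item We have $(x\cdot y)\cdot z=x\cdot(y\cdot z)$ for $m_0\otimes m_1\otimes m_2$-almost every $(x,y,z)$.
\item For $m_2$-almost every $z$, the map $y\mapsto y\cdot z$ is injective on an $m_1$-conull set.
\end{enumerate}
\end{lemma}

\begin{proof}
Both sides of (1) are equivariant maps on the triple composition, so they agree.

For (2), let $V_2$ be a right fundamental domain for $m_2$. The space $\Omega=(Z,m_1)\times(Z,m_2)/\Gamma$, where only the second factor is divided by the right action, is a self-coupling for $a(y,z\Gamma)b=(ayb,b^{-1}z\Gamma)$. Let $\Omega'$ be the quotient of $Z\times V_2\Gamma$ by the diagonal right action, with $a[x,z]b=[ax,b^{-1}z]$. The map $(y,z\Gamma)\mapsto[y\cdot z,z]$ from $\Omega$ to $\Omega'$ is equivariant.

The image measure is $\sigma$-finite. Indeed, on $\Omega'=Z\times V_2$, each function $(x,z)\mapsto c(ax)$ has integral $m_2(V_2)$, and these functions sum to $1$. So $\Omega'$ is a self-coupling by Lemma~\ref{lem:factor}. Let $\Delta$ be its canonical map. Uniqueness on $\Omega$ gives $\Delta[y\cdot z,z]=y$, and (2) follows.
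\end{proof}

\subsection{Conclusion}

An idempotent probability measure on a compact group is the Haar measure of a closed subgroup \cite{Wen}. We need an analogue in which the group is not given in advance. For $m\in\calc$, let $\mathbb{A}(m)$ be the Polish group of all measure-preserving automorphisms of $(Z,m)$ which commute with the left action. We let it act on the right. It contains $\Gamma$ as a discrete subgroup, since the right action has a fundamental domain. We write $R_z(x)=x\cdot z$ for $x\in(Z,m)$.

\begin{lemma}\label{lem:haar}
Let $m,m'\in\calc$ satisfy $m*m=m$ and $m*m'=m$. Then $R_z\in\mathbb{A}(m)$ for $m'$-almost every $z$, and $R_{y\cdot z}=R_yR_z$ for $m\otimes m'$-almost every $(y,z)$.
\end{lemma}

\begin{proof}
We begin with the case $m'=m$. Let $\mu$ be the probability measure induced by $m$ on $\Gamma\backslash Z$, which we identify with a left fundamental domain. The map $R_z$ descends to $\Gamma\backslash Z$. Let $\mu_z$ be the image of $\mu$ under it. Since $x\cdot(bz)=(x b)\cdot z$, the measure $\mu_z$ depends only on $\Gamma z$. The equation $m*m=m$ says that $\int\mu_z\,d\mu(z)=\mu$.

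By Lemma~\ref{lem:cancel}(1), we have $\mu_{y\cdot z}=(R_z)_*\mu_y$. Integrating over $y$ gives $\int\mu_{y\cdot z}\,d\mu(y)=\mu_z$. Let $\varphi$ be a bounded real Borel function, and put $g(z)=\mu_z(\varphi)$. Under $\mu\otimes\mu$, the variable $g(z)$ is a conditional expectation of $g(y\cdot z)$, and the two have the same law. So they are equal. Letting $\varphi$ range over a countable family, we get
\[(R_z)_*\mu_y=\mu_{y\cdot z}=\mu_z=(R_z)_*\mu.\]

Fix a generic $z$. By Lemma~\ref{lem:cancel}(2) and equivariance, $R_z$ is injective on a conull Borel subset of $\Gamma\backslash Z$. Almost every $\mu_y$ is carried by this subset, because their average is $\mu$. Hence $\mu_y=\mu$ for almost every $y$. So almost every $R_y$ is essentially injective and measure-preserving on $\Gamma\backslash Z$, that is, an automorphism. Being left-equivariant, it belongs to $\mathbb{A}(m)$.

For general $m'$, Lemma~\ref{lem:cancel}(1) says that $R_{y\cdot z}$ is $R_y$ followed by $R_z$. As $m*m'=m$, both $R_{y\cdot z}$ and $R_y$ are almost surely in $\mathbb{A}(m)$. So is $R_z$.
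\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:taut}]
Let $(m_i)_{i\ge 1}$ be dense in $\calc$, and put $m_0=\sum_i2^{-i}m_i$. Let $m$ be a limit point of the averages $\frac1n\sum_{j=1}^nm_0^{*j}$. By Lemma~\ref{lem:compact}, we have $m*m_0=m$, and then $m*m=m$. By Lemma~\ref{lem:haar}, the map $R_z$ preserves $m$ for $m_0$-almost every $z$. Hence $m*m_i=m$ for every $i$. By continuity,
\[m*m'=m\qquad\text{for all }m'\in\calc.\]

Write $\mathbb{A}=\mathbb{A}(m)$. We have $R_{azb}=aR_zb$. Let $\eta$ be the image of $m$ under $z\mapsto R_z$. This measure on $\mathbb{A}$ is invariant under $\Gamma$ on both sides, and it induces a probability measure on the Polish space $\Gamma\backslash\mathbb{A}$. Its stabilizer $G$ under right translations is thus a closed subgroup containing $\Gamma$. For almost every $z$, the map $R_z$ preserves $m$ and $R_yR_z=R_{y\cdot z}$ for almost every $y$, so $R_z\in G$.

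Hence $\eta$ is a nonzero, $\sigma$-finite, right-invariant measure on $G$. By the theorem of Mackey and Weil \cite{Mac}, the Polish group $G$ is locally compact. Since $\Gamma\backslash G$ has an invariant probability measure, $\Gamma$ is a lattice.

We prove (1). Let $\Omega$ be a self-coupling, and put $m'=[\Omega]$. By Lemma~\ref{lem:haar}, we have $R_z=R_y^{-1}R_{y\cdot z}\in G$ for $m'$-almost every $z$. The map $\omega\mapsto R_{z_\omega}$ is equivariant.

We prove (2). Let $\sigma$ be a probability measure on $G$ which is invariant under conjugation by $\Gamma$. Then $(Z,m)\times(G,\sigma)$ is a self-coupling for $a(z,g)b=(azb,b^{-1}gb)$. The maps $(z,g)\mapsto z$ and $(z,g)\mapsto zg$ are both equivariant, so they agree. Hence $g=1$ for $\sigma$-almost every $g$.
\end{proof}

\section{Applications}

\subsection{Quasi-isometries and peripheral subgroups}

We use the classification of lattice envelopes by Bader, Furman and Sauer \cite[Theorems~A and~1.4]{BFS2}. It applies to every finitely generated acylindrically hyperbolic group. It states that, up to passing to open subgroups of finite index and dividing by compact normal subgroups, a lattice embedding of such a group is of one of the following kinds:
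\begin{itemize}
\item an irreducible lattice in a center-free semisimple Lie group without compact factors;
\item an $S$-arithmetic lattice with both real and non-Archimedean factors, possibly up to a tree extension of the ambient group;
\item a lattice in a totally disconnected group, possibly discrete.
\end{itemize}

We also use two results of Behrstock, Dru\c{t}u and Mosher \cite[Theorems~4.1 and~4.8]{BDM}. They assume that no group in $\calp$ is hyperbolic relative to proper subgroups. First, a quasi-isometry of $\Gamma$ sends each peripheral coset within bounded Hausdorff distance of a peripheral coset, with a bound depending only on the quasi-isometry constants. Second, a group quasi-isometric to $\Gamma$ is hyperbolic relative to subgroups quasi-isometric to members of $\calp$.

The assumption holds for a one-ended group $P\in\cale$. Indeed, Section~\ref{sec:elementary} applies to every non-elementary relatively hyperbolic group. If $P$ were one, then Proposition~\ref{prop:elementary} for the coupling $\Omega=P$ would give a finite orbit in its boundary.

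\begin{proof}[Proof of Corollary~\ref{cor:qi}]
Let $G$ be given by Theorem~\ref{theo:taut}. The group $\Gamma$ has infinite normal subgroups of infinite index \cite{DGO}. So Margulis' normal subgroup theorem excludes the higher rank and $S$-arithmetic cases above, and rank one is excluded by assumption. Hence the identity component of $G$ is compact. Theorem~\ref{theo:taut}(2), applied to Haar measures, shows that $G$ has no nontrivial compact normal subgroup. So $G$ is totally disconnected.

Let $K$ be a compact open subgroup. The covolume of a lattice $\Lambda'$ is the sum of the numbers $\mathrm{vol}(K)/|\Lambda'\cap gKg^{-1}|$ over the double cosets $\Lambda'gK$. A lattice with bounded torsion is therefore cocompact. This applies to $\Gamma$, and to the image of $\Lambda$ given by Theorem~\ref{main}. Thus $G$ is compactly generated, and both groups act properly and cocompactly on a Cayley--Abels graph $\mathcal{Y}$ of $G$. The last assertion follows from \cite{BDM}.
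\end{proof}

\subsection{Superrigidity}

The Hilbert--Smith theorem \cite{OAI} states that a locally compact second countable group which acts continuously and faithfully on a connected manifold is a Lie group.

\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
We keep the notation of the previous proof, and view the cosets $\Gamma_\pi$ in $\mathcal{Y}$ through an orbit map. By \cite{BDM}, the group $G$ permutes $\Pi$, in such a way that $g\Gamma_\pi$ is uniformly Hausdorff close to $\Gamma_{g\pi}$. The sets $\mathcal{Y}_\pi=\bigcup_{g\in G}g\Gamma_{g^{-1}\pi}$ are thus uniformly close to the cosets, and they are permuted by $G$.

Glue a combinatorial horoball along each $\mathcal{Y}_\pi$, using the metric of $\mathcal{Y}$. As peripheral subgroups are undistorted, we get a locally finite graph quasi-isometric to $X$. Distinct sets $\mathcal{Y}_\pi$ have uniformly bounded intersections, so the stabilizer of each one is open, and $G$ acts continuously and properly on this graph. It therefore acts continuously on $M$, with compact kernel. This kernel is trivial. So $G$ is a totally disconnected Lie group, that is, a discrete group. Its lattices have finite index, and Theorem~\ref{main} shows that $\Gamma$ is ME-superrigid.

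For the second assertion, $\pi_1N$ is finitely presented, torsion-free and hyperbolic relative to its cusp subgroups, and its Bowditch boundary is a sphere of dimension at least $2$, see \cite{Bow}. The cusp subgroups are virtually nilpotent. They are fundamental groups of closed aspherical manifolds of dimension at least $2$, hence one-ended.
\end{proof}

\subsection{Examples}\label{sec:examples}

\paragraph*{The condition on the boundary.} Suppose that the peripheral subgroups are finitely presented, torsion-free and one-ended, and that $\bone(\Gamma)=0$. Suppose also that $\Gamma$ does not split relative to $\calp$ over a finite, two-ended or parabolic subgroup. Then $M$ is connected, locally connected and has no global cut point, by work of Bowditch \cite{Bow,Bow2}. It is not a circle, as $\bone(\Gamma)=0$. So it has no non-parabolic local cut point, by a theorem of Haulmark \cite{Hau}. A parabolic point $\pi$ is not a local cut point either, because its one-ended stabilizer acts properly and cocompactly on $M\setminus\{\pi\}$.

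\paragraph*{Prescribed peripheral subgroups.} Let $P\in\cale$ be finitely presented, torsion-free and one-ended. By small cancellation \cite{AMO,Osi}, the group $P*\ZZ$ and an infinite torsion-free hyperbolic Kazhdan group have a common quotient $\Gamma$ which is finitely presented, torsion-free and non-elementary hyperbolic relative to $P$. Being Kazhdan, $\Gamma$ does not split and has $\bone(\Gamma)=0$. So Theorem~\ref{main} applies to it.

\paragraph*{Free-by-cyclic groups.} Let $\Gamma=F_n\rtimes_\phi\ZZ$, with $\phi$ of exponential growth. Then $\bone(\Gamma)=0$ \cite{Luc}, and $\Gamma$ is hyperbolic relative to mapping tori of polynomially growing automorphisms of nontrivial free groups \cite{DL}. Each of these has a finite index subgroup which is built from copies of $\ZZ$ by successive amalgams and HNN extensions over $\ZZ$, see \cite{Macu}. So they belong to $\cale$. Theorem~\ref{main} therefore applies whenever $\Gamma$ has no relative splitting over a cyclic or parabolic subgroup.

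\end{document}
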